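\documentclass[11pt,a4paper,leqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{claim}{Claim}
\newenvironment{claimproof}{\par\noindent\textit{Proof of Claim.}}{\hfill$\diamond$\par\medskip}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Cone}{\mathcal C}
\newcommand{\Lb}{\overline L}
\newcommand{\Ar}{\mathcal A}
\newcommand{\x}{\mathbf x}
\newcommand{\vt}{\vartheta}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\spt}{spt}

\title[Exponential Blow-Up for LMCF]{Exponential Curvature Blow-Up for Lagrangian Mean Curvature Flow}
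\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a closed, immersed, exact, zero-Maslov Lagrangian mean curvature flow in $\C^9$ whose second fundamental form blows up at the rate $\exp\big((c+o(1))(T-t)^{-2}\big)$, while its mean curvature stays bounded. Thus the curvature of a closed mean curvature flow in Euclidean space obeys no polynomial bound. The singularity is stable under equivariant exact perturbations, and it also occurs for a complete almost-calibrated flow. The tangent flow is a multiplicity-one special Lagrangian cone with smooth connected link. The Type II model is a new complete special Lagrangian which approaches this cone only logarithmically. We obtain it from a planar Monge--Amp\`ere equation.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

When a closed mean curvature flow becomes singular at a finite time $T$, its second fundamental form $\mathbf A$ grows at least like $(T-t)^{-1/2}$. A basic question is how much faster it can grow. Faster rates occur at the degenerate neckpinches of Angenent--Vel\'azquez~\cite{AV} and at the singularities of Vel\'azquez~\cite{Vel} modeled on the Simons cone, some of which have bounded mean curvature by work of Stolarski~\cite{Sto}. The question is especially natural for Lagrangian mean curvature flow (LMCF) of zero Maslov class, the setting of the Thomas--Yau--Joyce program~\cite{Joy15}, because there every singularity is of Type II~\cite{Nev}. Lagrangian neck pinches were analyzed by Lotay--Schulze--Sz\'ekelyhidi~\cite{LSS}, Li--Sz\'ekelyhidi~\cite{LS}, and Sz\'ekelyhidi~\cite{Sze}. Building on their spectral analysis~\cite{SS1}, Stolarski--Su~\cite{SS2,SS3} obtained the rates $(T-t)^{-K/2}$ for all integers $K\ge2$ in dimensions $n\geq4$, with bounded mean curvature when $K\ge3$. To our knowledge, every rate found so far for a closed mean curvature flow, Lagrangian or not, is bounded by a power of $(T-t)^{-1}$.

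There is a heuristic reason for this. Suppose the tangent flow is a minimal cone $\Cone$, and that at small scales the flow resembles a shrinking desingularization $a(t)\Lb$ of $\Cone$. The deviation from $\Cone$ at the parabolic scale is governed by a linear heat equation, so it decays like a power of $T-t$. If $\Lb$ approaches $\Cone$ at a power rate, matching the two scales makes $a(t)$ a power of $T-t$ as well. If instead $\Lb$ approaches $\Cone$ logarithmically, the same matching makes $a(t)$ exponentially small. This second regime is the subject of the present paper.

The main difficulty is to find such an $\Lb$. Adams--Simon~\cite{AS} showed that non-integrable Jacobi fields can produce minimal submanifolds converging logarithmically to a cone, and Chen--Lien~\cite{CL} recently constructed special Lagrangian germs of this kind at the Harvey--Lawson cones in $\C^8$ and $\C^9$. These constructions stay close to the cone. A Type II model must instead leave the cone and close up smoothly. It must also be symmetric enough to exclude every deformation decaying at a power rate, since such a deformation would take over the dynamics. For comparison, Sun--Zhang~\cite{SZ} proved that logarithmic convergence is impossible for complete Calabi--Yau metrics with Euclidean volume growth and quadratic curvature decay.

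We work in $\C^9=\C^8\times\C$ with the special Lagrangian (SL) cone
\[
\Cone=\big\{(\sqrt8\,\rho\, e^{is}\mathbf n,\ \rho\, e^{-8is})\ :\ \rho\ge0,\ s\in\R,\ \mathbf n\in\mathbb S^7\subset\R^8\big\}.
\]
Its link is an embedded $(\mathbb S^7\times\mathbb S^1)/\Z_2$, and it belongs to the family of twisted products studied by Haskins--Kapouleas~\cite{HK}. Let $G$ be the compact group generated by $SO(8)$, complex conjugation, and the rotation $(\mathbf z,\zeta)\mapsto(e^{\pi i/6}\mathbf z,e^{-4\pi i/3}\zeta)$. Our main result is the following.

\begin{theorem}[Exponential Blow-Up]\label{thm main}
For every $c>0$ there is a smooth, closed, immersed, exact, zero-Maslov, $G$-invariant LMCF $\{L(t)\}_{t\in[0,T)}$ in $\C^9$, with $T<\infty$, such that:
\begin{enumerate}
\item the flow becomes singular only at the origin, and
\[
\lim_{t\nearrow T}\,(T-t)^2\,\log\sup_{L(t)}|\mathbf A|=c;
\]
\item the mean curvature satisfies $\sup_{t<T}\sup_{L(t)}|\mathbf H|<\infty$;
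\item the tangent flow at $(0,T)$ is unique and equals $\Cone$ with multiplicity one;
\item for a scale $a(t)$ comparable to $1/\sup_{L(t)}|\mathbf A|$, the rescalings $a(t)^{-1}L(t)$ converge locally smoothly to the special Lagrangian $\Lb$ of Theorem~\ref{thm SL};
\item properties (1)--(4) persist, with new values of $T$ and $c$, under all sufficiently $C^\infty$-small $G$-equivariant exact Lagrangian perturbations of $L(0)$.
\end{enumerate}
There is also a complete, non-compact, almost-calibrated flow satisfying (1)--(4). It starts from a compactly supported Hamiltonian perturbation of a dilate of $\Lb$, and its Lagrangian angle can be taken arbitrarily small.
\end{theorem}

Exact $G$-invariant Lagrangians near $\Cone$ are graphs of potentials $u(\rho,s)$; see Subsection~\ref{sub coho}. In these terms the Type II model is described as follows.

\begin{theorem}[A Logarithmically Conical Special Lagrangian]\label{thm SL}
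There is a connected, smooth, properly immersed, exact, $G$-invariant special Lagrangian $\Lb$ in $\C^9$ without boundary which, outside a compact set, is the graph over $\Cone$ of a potential
\[
u=\frac{\rho^2}{\sqrt{\log\rho}}\left(\sqrt{\tfrac{33}{35}}\,\sin 12s+o(1)\right)\qquad\text{as }\rho\to\infty.
\]
In particular, $r^{-1}\Lb$ converges to $\Cone$ with multiplicity one, at the rate $(\log r)^{-1/2}$ and no faster.
\end{theorem}

Section~\ref{sec prelim} shows that an almost special Lagrangian near $\Cone$ is governed by a single amplitude $b$, which satisfies $\rho\,\partial_\rho b\approx-\frac{35}{66}b^3$. Section~\ref{sec SL} proves Theorem~\ref{thm SL}. The SL equation becomes a real Monge--Amp\`ere equation on a cover of the punctured plane; related reductions for $U(1)$-invariant SL threefolds are due to Joyce~\cite{Joy05} and Esfahani--Li~\cite{EL}. The key point is that exactness is a monotone condition at the puncture, so that Perron's method applies, and that the same condition forces smoothness. Section~\ref{sec flow} proves Theorem~\ref{thm main}. The flow is trapped near the dilates of $\Lb$, its amplitude is driven to zero linearly in $T-t$, and the equation for $b$ then gives $\log(1/a)\sim(T-t)^{-2}$. Computations are collected in Appendix~\ref{app}.

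Finally, we comment on the scope of the results. The analogue of $\Cone$ in $\C^n$ carries the Jacobi field we need when $2n(n-1)$ is a perfect square, and $n=9$ is the first such $n\ge3$. Taking products with large figure-eight curves, or with lines, gives the same rate with bounded mean curvature in every dimension $n\geq9$. We make no claim about $n\le8$, about embedded flows, or about perturbations that break the symmetry.

\section{Preliminaries}\label{sec prelim}

\subsection{Lagrangian Mean Curvature Flow in $\C^9$}
We write $\x$ for the position vector and set
\[
\lambda=\tfrac12\sum(y_jdx_j-x_jdy_j),\qquad \omega=-d\lambda,\qquad \Omega=i\,dz_1\wedge\dots\wedge dz_9 .
\]
The angle $\theta$ of an oriented Lagrangian $L$ is defined by $\Omega|_L=e^{i\theta}dV$, and $\mathbf H=J\nabla\theta$. We call $L$ \emph{zero-Maslov} if $\theta$ is real-valued, \emph{SL} if $\theta=0$, and \emph{exact} if $\lambda|_L=d\beta$. On an exact SL, $\beta$ is harmonic and $|\nabla\beta|=\frac12|\x^\perp|$.

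We use the following standard facts. A proper immersion for which $\mathbf A$ and each of its derivatives is bounded has a unique maximal mean curvature flow $F_t$, $t\in[0,T)$, with bounded curvature on compact time intervals~\cite{CY}. If $T<\infty$, then $\sup|\mathbf A|\to\infty$. The flow preserves symmetries and the class of exact zero-Maslov Lagrangians, and $\partial_t\theta=\Delta\theta$.

We also use \emph{pseudolocality}, which follows from the localized monotonicity formula, White's regularity theorem~\cite{Whi} and interior estimates (cf.~\cite{CY}). Suppose the initial data of a sequence of proper flows converge in $C^{10}_{loc}(U)$, with multiplicity one, to an embedded submanifold of an open set $U$. If $t_j\to0$, then the time $t_j$ slices converge to the same submanifold in $C^5_{loc}(U)$.

\subsection{Cohomogeneity-Two Lagrangians}\label{sub coho}
\begin{definition}
A function is \emph{odd} if it is preserved by the holomorphic elements of $G$ and changes sign under the others. A \emph{$G$-Lagrangian} is a proper, exact, zero-Maslov, $G$-equivariant Lagrangian immersion of a connected manifold whose angle is odd.
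\end{definition}

An $SO(8)$-invariant Lagrangian lies in the zero set of the moment map, which consists of the points $(z\mathbf n,\zeta)$ with $z,\zeta\in\C$ and $\mathbf n\in\mathbb S^7$. We call $\{z=0\}$ the \emph{axis}. Off the axis we write
\[
z=\sqrt Z\,e^{is},\qquad \zeta=e^{-8is}(\rho+i\eta),\qquad p=4(\rho^2+\eta^2)-\tfrac12Z,
\]
where $s\in\R/\pi\Z$. Then $\Cone=\{\eta=p=0,\ \rho>0\}$ away from the origin, and
\begin{equation}\label{eq liouville}
\lambda=\eta\,d\rho+p\,ds-\tfrac12d(\rho\eta).
\end{equation}
Hence an exact $G$-invariant Lagrangian which is $C^1$-close to an annulus in $\Cone$ is the \emph{graph}
\begin{equation}\label{eq graph}
\eta=u_\rho,\qquad p=u_s,\qquad\text{that is,}\qquad Z=8\rho^2+8u_\rho^2-2u_s,
\end{equation}
of a unique potential $u(\rho,s)$ which is odd and $\frac\pi6$-periodic in $s$.

\subsection{Notation}
For a graph we put
\[
\sigma=\log\rho,\qquad v=\rho^{-2}u,\qquad \phi=\sin12s .
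\]
The \emph{amplitude} $b(\rho)$ is the coefficient of $\phi$ in the Fourier series of $v$, and $b'=\partial_\sigma b$. For a function $g(\rho,s)$, the quantity $|g|_k(\rho)$ is the supremum over $s$ of its $(\sigma,s)$-derivatives of order at most $k$. We fix
\[
\kappa=\tfrac{35}{66},\qquad\gamma=\tfrac{19}{10}.
\]
The ball of radius $r$ about the origin is $B_r$. Constants $C$ may change from line to line, and $f\sim g$ means $C^{-1}g\le f\le Cg$.

\subsection{Lagrangians Near the Cone}
The next lemma is proved in Appendix~\ref{app angle}.

\begin{lemma}[The Angle of a Graph]\label{lem angle}
The graph of $u$ has angle $\theta=\arg(D+iN)$, where
\begin{align}
N&=(Z+64u_\rho^2)u_{\rho\rho}-16u_\rho u_{\rho s}+u_{ss}+64\rho u_\rho,\label{eq N}\\
D&=Z+\tfrac12Z_\rho(8\rho-u_{\rho s})+\tfrac12Z_su_{\rho\rho}.\notag
\end{align}
Setting $v_1=v_\sigma+2v$ and $v_2=v_{\sigma\sigma}+3v_\sigma+2v$, we have $\rho^{-2}N=\mathcal Lv+Q(v)$ with
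\[
\mathcal Lv=8v_{\sigma\sigma}+88v_\sigma+144v+v_{ss},\qquad Q(v)=-2v_sv_2-16v_1\partial_sv_1+72v_1^2v_2 .
\]
For graphs with $|v|_2$ small, $\rho^{-2}D=72+O(|v|_2)$, and LMCF is the equation $u_t=\theta$.
\end{lemma}

Since $\mathcal L\phi=0$, the amplitude is neutral at the linear level. The following proposition computes its nonlinear drift. Its proof is a center manifold estimate in the spirit of~\cite{AS}.

\begin{proposition}[The Amplitude Equation]\label{prop amp}
There are constants $C_0,\delta_0>0$ with the following property. Let $0\le\rho_0<\rho_1\le\infty$ and $\mu\ge\rho_1^{-\gamma}$. Suppose a graph over $\rho_0<\rho<\rho_1$ satisfies $|v|_3\le\delta_0$ and $|\theta|_1\le\mu\rho^\gamma$. Put
\[
E_-=(\rho_0/\rho)^2,\qquad E_+=\mu\rho^\gamma,\qquad E=E_-+E_+ .
\]
Then for $10\rho_0<\rho<\rho_1/10$,
\begin{equation}\label{eq amp}
|v-b\phi|_2\le C_0(b^2+E),\qquad |b'+\kappa b^3|\le C_0(b^4+E).
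\end{equation}
\end{proposition}

\begin{proof}
It suffices to treat $0<\rho_0<\rho_1<\infty$ and arbitrary $\mu\ge0$, with $(\rho/\rho_1)^2$ added to $E$; the statement then follows by exhaustion. Fix $\sigma_*=\log\rho_*$, let $b_*=b(\rho_*)$, and define
\[
\|g\|_k=\sup_\sigma e^{-2|\sigma-\sigma_*|}\,\|g\|_{C^{k,1/2}([\sigma-1,\sigma+1]\times\R)} .
\]
Let $g$ be odd and compactly supported in $\sigma$, and suppose its $\phi$-coefficient $g_1$ vanishes at $\sigma_*$. We claim that
\begin{equation}\label{eq linear}
\|g\|_2\le C\|\mathcal Lg\|_0 .
\end{equation}
On the mode $\sin 12js$, the characteristic roots of $\mathcal L$ solve $\alpha^2+11\alpha=18(j^2-1)$. For $j\ge2$ they have opposite signs and $|\alpha|>3$. So on these modes the Green's kernel is $O(e^{-3|\sigma-\tilde\sigma|})$ as an operator on $L^2(ds)$. For $j=1$ we have
\[
g_1'(\sigma)=\frac18\int_{-\infty}^\sigma e^{-11(\sigma-\tilde\sigma)}(\mathcal Lg)_1\,d\tilde\sigma,
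\]
and we integrate this from $\sigma_*$. Thus $\|g(\sigma,\cdot)\|_{L^2}\le Ce^{2|\sigma-\sigma_*|}\|\mathcal Lg\|_0$, and Schauder estimates give \eqref{eq linear}.

By Appendix~\ref{app approx}, the function
\begin{equation}\label{eq V}
V=b_*\phi-\tfrac{17}{18}b_*^2\sin24s+\tfrac{253}{288}b_*^3\sin36s-\kappa b_*\tanh\!\big(b_*^2(\sigma-\sigma_*)\big)\phi
\end{equation}
satisfies $|V|_3\le C|b_*|$ and $\|\mathcal LV+Q(V)\|_0\le Cb_*^4$. Apply \eqref{eq linear} to $g=\chi\cdot(v-V)$, where $\chi(\sigma)$ cuts off within distance $1$ of the two ends. We have $\mathcal Lv+Q(v)=\rho^{-2}D\tan\theta$. Moreover, $Q(v)-Q(V)$ is a second-order linear operator applied to $v-V$, with coefficients of size $O(\delta_0)$ in $C^1$. Therefore
\[
\|g\|_2\le C\big(\delta_0\|g\|_2+b_*^4+\mu\rho_*^\gamma+(\rho_0/\rho_*)^2+(\rho_*/\rho_1)^2\big).
\]
For small $\delta_0$ the first term is absorbed. Evaluating at $\sigma_*$ gives \eqref{eq amp}.
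\end{proof}

The constant $C_0$ is unaffected by decreasing $\delta_0$, so we assume $\delta_0\ll1/C_0\le1$ from now on.

\begin{corollary}\label{cor amp}
In the setting of Proposition~\ref{prop amp}:
\begin{itemize}
\item[(i)] If $\rho_0=0$, then $|v|_2\le C\mu\rho^\gamma$ for $\rho<\rho_1/10$.
\item[(ii)] If $\rho_1=\infty$ and $\mu=0$, then as $\rho\to\infty$ either $|v|_2=O(\rho^{-1})$ or $b^2\log\rho\to\frac1{2\kappa}=\frac{33}{35}$.
\end{itemize}
\end{corollary}

\begin{proof}
(i) The function $y=|b|-C_0E_+$ satisfies $y'\le-\frac\kappa2y^3$ wherever it is positive. If it were positive somewhere, it would become unbounded as $\sigma$ decreases. Hence $|b|\le C_0E_+$, and \eqref{eq amp} applies.

(ii) If $|b|\le\rho^{-1}$ for all large $\rho$, the first alternative holds. Otherwise $|b|>\rho^{-1}$ at some very large $\rho$. While this inequality holds we have $|b'|\le|b|/10$, so it persists and $|b|\ge C^{-1}\rho^{-1/10}$. Hence eventually $E\le b^4$ and $|(b^{-2})'-2\kappa|\le4C_0|b|$. This gives first $b\to0$ and then the second alternative.
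\end{proof}

\section{Construction of the Special Lagrangian}\label{sec SL}

In this section we prove Theorem~\ref{thm SL}. Subsection~\ref{sub MA} reduces the problem to a Monge--Amp\`ere equation, Subsection~\ref{sub reg} proves regularity along the axis, and Subsection~\ref{sub exist} produces an entire solution. Subsection~\ref{sub asymp} gives the asymptotics and a rigidity property needed for the flow.

\subsection{A Monge--Amp\`ere Equation}\label{sub MA}
Put $W=z^8=Re^{i\vt}$, so that $\vt=8s\in\R/8\pi\Z$, and let $\ell=2\pi/3$ and $e_\vt=(\cos\vt,\sin\vt)$.

\begin{definition}
A continuous function $f(R,\vt)$ on $\{0\le R<R_1\}$, independent of $\vt$ at $R=0$, is \emph{admissible} if it is even and $2\ell$-periodic in $\vt$, and is convex as a function of $W$ on every sector of opening at most $\pi$. It is \emph{monotone} if it is non-increasing in $\vt\in[0,\ell]$. A \emph{solution} is an admissible function satisfying, in the sense of Alexandrov,
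\begin{equation}\label{eq MA}
\det D^2f=\tfrac1{64}R^{-7/4}\qquad\text{for }R>0 .
\end{equation}
\end{definition}

In two dimensions, Alexandrov solutions with positive analytic right-hand side are strictly convex and analytic, and locally uniform limits of solutions are smooth limits. We use these facts, the comparison principle, and solvability of the Dirichlet problem on discs; see~\cite{Fig}.

To a solution $f$ we associate the $G$-invariant embedded submanifold
\[
L_f=\{(z\mathbf n,\zeta):\ z\ne0,\ \bar\zeta=\nabla f(W)\},\qquad\text{on which}\quad\rho=f_R,\quad\eta=-f_\vt/R .
\]
Since $|dz/dW|^2=\frac1{64}R^{-7/4}$, equation \eqref{eq MA} says that $L_f$ is Lagrangian. Since
\[
iz^7dz\wedge d\zeta=\tfrac18\Delta f\,dW_1\wedge dW_2,
\]
it is SL, and its volume over a set of $W$'s is $\omega_8\int\Delta f\,dW$, where $\omega_8$ is the volume of the unit ball in $\R^8$. The cone $\Cone$ corresponds to $f_0=\frac{\sqrt8}9R^{9/8}$, and $r^{-1}L_f$ corresponds to $r^{-9}f(r^8R,\vt)$. For an open interval $I$ we write $L_I=L_f\cap\{\vt\in I\}$.

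A \emph{support function} is an even, $2\ell$-periodic function $k(\vt)$ with $k+k''\ge0$ as a measure; equivalently, $Rk$ is admissible. For admissible $f$ and a support function $k$, set
\[
h(\vt)=h_f(\vt)=\lim_{R\searrow0}\frac{f(R,\vt)-f(0)}R,\qquad\Ar(k)=\frac12\int_0^{2\ell}(k^2-k'^2)\,d\vt .
\]
Geometrically, $L_f$ meets the axis along the locally convex curve with support function $h$, and $\Ar(h)$ is the signed area swept out by one period of this curve.

\begin{lemma}\label{lem h}
Let $f$ be admissible.
\begin{itemize}
\item[(i)] $h$ is a support function, $h(\vt)+h(\vt+\pi)\ge0$, and $f\ge f(0)+Rh$. For $r<R_1$ we have $|\nabla f|\le Cr^{-1}\osc_{R\le r}f$ on $\{R\le r/2\}$.
\item[(ii)] If $k\le h$ is a support function, then $\Ar(k)\le\Ar(h)$.
\item[(iii)] We have $h(\frac\pi2)\geq0$. If $h(\frac\pi2)=0$, then $\Ar(h)\le0$, with equality only if $h=h(0)\max\{\cos\vt,0\}$ on $[-\ell,\ell]$.
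\item[(iv)] If $f$ is a solution, the integral of $\lambda$ over one period of any circle $R=\mathrm{const}$ in $L_f$ equals $\Ar(h)$. Hence $L_f$ is exact if and only if $\Ar(h)=0$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Convexity along lines through $R=0$ gives the two inequalities, and shows that $|f-f(0)|\le Rr^{-1}\osc_{R\le r} f$. The function $Rh$ is a limit of admissible functions. The gradient bound at a point follows from convexity on the disc of radius $R/2$ about it.

(ii) We have $2\Ar(h)-2\Ar(k)=\int(h-k)\big((h+k)+(h+k)''\big)\ge0$.

(iii) The first assertion follows from (i) and evenness. If $h(\frac\pi2)=0$, the convex function $Rh$ vanishes on the boundary of the half-plane $|\vt|\le\frac\pi2$, so $h=h(0)\cos\vt$ there. Thus $2\Ar(h)=\int_{\pi/2}^{5\pi/6}(h^2-h'^2)$. Since $h$ vanishes at both endpoints, Wirtinger's inequality applies.

(iv) The integral is independent of $R$, and by \eqref{eq liouville} it equals $\int(p\,ds-\rho\,d\eta)$. As $R\searrow0$, Dini's theorem gives $\rho\to h$ uniformly, and convexity gives $\eta\to-h'$ boundedly almost everywhere. The measures $\rho\,d\vt-d\eta$ are non-negative by convexity and converge weakly to $h+h''$. The limit of the integral is therefore $\frac12\int(h^2+h'^2)-\int h'^2=\Ar(h)$. Six periods generate $H_1(L_f)$.
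\end{proof}

\subsection{Regularity Along the Axis}\label{sub reg}
Let $P_\vt=e^{i\vt/8}\R^8\times ie^{-i\vt}\R$. Off the axis, this SL plane is the set on which $\rho=0$ and $s=\vt/8$.

\begin{lemma}[Tangent Cones]\label{lem cones}
Let $f$ be a solution and let $L$ be $L_f$ or $L_I$. Let $\x_0$ be a point of the axis lying in the closure of $L$, but not in the closure of the edges $\{\vt\in\partial I\}$. Then near $\x_0$, $L$ is an integral cycle calibrated by $\re\Omega$. For any tangent cone $K$ at $\x_0$, either $\spt K$ is a union of planes $P_\vt$, or $\vt$ takes every value on $\spt K\cap\{z\neq0\}$.
\end{lemma}

\begin{proof}
Since $\nabla f$ is bounded near $R=0$, the divergence theorem gives $\int_{R<r}\Delta f\le Cr$. So $L\cap\{|z|<\tau\}$ has volume $O(\tau^8)$, and a cutoff in $|z|$ shows that $L$ has no boundary near $\x_0$. It is thus area-minimizing there. In particular, blow-ups converge to calibrated cones, together with their masses and supports~\cite{Sim}.

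At almost every point off the axis, the tangent plane of $K$ contains the radial direction and the tangent space of the $SO(8)$-orbit. The SL condition then determines the remaining direction, which in the variables $(z,\zeta)$ is
\[
X=(i\bar z^7\bar\zeta,\,-i\bar z^8).
\]
A cycle tangent to a smooth vector field is invariant under its flow, by Cartan's formula. The field $X$ preserves $|\x|$ and $\re(z^8\zeta)=R\rho$, and $Xs=R\rho/|z|^2$. A trajectory with $\rho\ne0$ therefore stays away from the axis, and $\vt$ takes every value on it. A trajectory with $\rho=0$ is an open half-circle in some $P_\vt$, and its dilates and rotations fill $P_\vt$ minus the axis. Finally, the axis carries no mass, so $\spt K$ is the closure of its part off the axis.
\end{proof}

\begin{lemma}[Local Regularity]\label{lem local}
Let $f$ be a solution, $\xi\in\R^2$, and $I$ an interval of length less than $\pi$ with $h>\xi\cdot e_\vt$ at both endpoints. Suppose $(0,\bar\xi)$ lies in the closure of $L_I$. Then near this point the closure is a smooth embedded SL, and $\vt$ extends smoothly to it. The tangent plane at $(0,\bar\xi)$ is $P_\vt$.
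\end{lemma}

\begin{proof}
After subtracting an affine function on the sector, we may assume $\xi=0$ and $f(0)=0$. On the edges $|\zeta|\ge f_R\ge h>0$, so Lemma~\ref{lem cones} applies. A tangent cone $K$ is thus supported on planes $P_\vt$ with $\vt\in\bar I$. The inequality
\[
(W-\tilde W)\cdot\big(\nabla f(W)-\nabla f(\tilde W)\big)\ge0
\]
passes to $\spt K$. For points on two planes $P_\vt$ and $P_{\tilde\vt}$, it gives $t\sin(\vt-\tilde\vt)\ge0$ for all $t\in\R$. So there is only one plane, and after a rotation it is $P_0$.

We next bound the multiplicity. Let $f_j$ be the rescalings converging to $K$, and let $U_j=\{|W|<1,\ |\nabla f_j|<1\}$. Convergence of supports shows that on $U_j$ we have $W_2\to0$, $\partial_1f_j\to0$ and $W_1\geq-o(1)$ uniformly. By strict convexity the maps $(W_1,\partial_2f_j)$ and $(\partial_1f_j,W_2)$ are injective. Their Jacobians are $\partial_{22}f_j$ and $\partial_{11}f_j$, and the images of $U_j$ have areas at most $2+o(1)$ and $o(1)$. The mass of $K$ in $\{|z|<1,|\zeta|<1\}$ is therefore at most $2\omega_8$, which is the volume of $P_0$ in that set.

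Hence $K=P_0$ with multiplicity one. By Allard's theorem~\cite{Sim}, the closure of $L_I$ is locally a smooth graph over $P_0$. By $SO(8)$-equivariance, $\im(z\mathbf n)$ is then $\re(z\mathbf n)$ times a smooth function, and this function is $\tan s$.
\end{proof}

Lemma~\ref{lem local} says nothing when $h\equiv0$. We now show that this case is trivial.

\begin{lemma}\label{lem vertex}
If $f$ is a monotone solution with $h\equiv0$, then $f-f_0$ is constant.
\end{lemma}

\begin{proof}
Assume $f(0)=0$, so that $f\ge0$. The curve $\vt=0$ in $L_f$ has $z,\zeta>0$ and tends to the origin. Let $K$ be a tangent cone of $L_f$ at the origin, with corresponding rescalings $f_j$.

\begin{claim}\label{claim bdd}
The functions $f_j$ are locally bounded.
\end{claim}
\begin{claimproof}
Suppose first that $\spt K$ has no point with $z\ne0$ and $\vt=0$. Then the curve $\vt=0$ shows that $(0,1)\in\spt K$, and Lemma~\ref{lem cones} shows that $\spt K$ is a union of planes $P_\vt$. On each plane $\eta$ takes both signs, whereas monotonicity gives $\eta\geq0$ for $0<\vt<\ell$. Hence each of these planes has $\vt\in\ell\Z$. But $(0,1)\in P_\vt$ only when $\cos\vt=0$, a contradiction.

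So for any $R_\infty>0$ there are points $(R_j,\vt_j)\to(R_\infty,0)$ at which $\nabla f_j$ is bounded. At these points $f_j\le R_j\partial_Rf_j$ is bounded too. Evenness and convexity bound $f_j(R_j\cos\vt_j,0)$, and monotonicity then bounds $f_j$ on $\{R\le R_\infty/2\}$.
\end{claimproof}

\begin{claim}\label{claim cone}
The functions $f_j$ converge to $f_0$.
\end{claim}
\begin{claimproof}
Since $K$ is a cone, any subsequential limit is a monotone solution of the form $R^{9/8}g(\vt)$ with $g>0$. Equation \eqref{eq MA} reads $9g(g''+\frac98g)-g'^2=1$, so $y=g^{8/9}$ solves
\[
y''+y=\tfrac8{81}y^{-5/4}.
\]
Periodic solutions of such equations were classified by Andrews~\cite{And}, but a short argument suffices here. Differentiating gives $y'''=-\frac94y'-\frac54y'y''/y$. Hence $\psi=y^{5/12}y'$, which vanishes at $0$ and $\ell$, satisfies
\[
\psi''+\tfrac94\psi=-\tfrac{35}{144}\,y^{-19/12}\,y'^3\ge0\qquad\text{on }[0,\ell].
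\]
Integrating against $\sin\frac32\vt$ gives $y'\equiv0$.
\end{claimproof}

Since $K$ was arbitrary and $L_f$ is exact, near the origin $L_f$ is the graph of a potential $u$ with $|v|_3\to0$ as $\rho\to0$. Corollary~\ref{cor amp}(i) gives $u=O(\rho^{2+\gamma})$. For $0\le s\le\frac\pi{12}$ we have $u_\rho=\eta\ge0$, and so $u\ge0$. Regard $N=0$ in \eqref{eq N} as a linear elliptic equation $\mathcal Pu=0$ with no zeroth-order term. For small $\rho$,
\[
\mathcal P(\rho^{7/2}\phi^2)=\rho^{7/2}\big(6\sin^212s+288\cos^212s+o(1)\big)>0 .
\]
If $u\not\equiv0$, the strong maximum principle and the Hopf lemma give $u\ge C^{-1}\rho^{7/2}\phi^2$ on a small arc $\rho=\mathrm{const}$, $0\le s\le\frac\pi{12}$. By comparison the inequality holds for all smaller $\rho$. This contradicts $2+\gamma>\frac72$. Thus $u\equiv0$, and $f=f_0$ by analyticity.
\end{proof}

\begin{proposition}[Exactness Implies Smoothness]\label{prop smooth}
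Let $f$ be a monotone solution with $\Ar(h)=0$, and suppose $f-f_0$ is not constant. Then $h(0)>0$, and the closure $M_f$ of $\{(\x,\vt(\x)):\x\in L_f\}$ in $\{R<R_1\}\times\R/8\pi\Z$ is a smooth manifold. Its projection to $\C^9$ is an exact, $G$-equivariant SL immersion, which is proper if $R_1=\infty$.
\end{proposition}

\begin{proof}
Lemma~\ref{lem vertex} gives $h\not\equiv0$, so $h(0)=\max h>0$ by Lemma~\ref{lem h}(i).

We first show that $h(\frac\pi2)>0$. Otherwise $h=h(0)\max\{\cos\vt,0\}$ on $[-\ell,\ell]$ by Lemma~\ref{lem h}(iii). Then $\nabla f\to0$ along every ray with $\frac\pi2<\vt<\frac{5\pi}6$, so $\vt$ has no limit at the origin. This contradicts Lemma~\ref{lem local} with $\xi=0$ and $I=(\frac\pi3,\pi)$.

Next, $h+h''$ vanishes on no open interval of length $\pi$. Such an interval would contain a multiple of $\ell$, so by symmetry we could take it to be centered at $0$ or at $\ell$. In the first case $h(\frac\pi2)=0$. In the second case $h(\frac\pi6)=0<h(\frac\pi2)$, which contradicts monotonicity.

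Now let $((0,\bar\xi),\vt_0)\in M_f$ and $k=h-\xi\cdot e_\vt$. Convexity gives $k\ge0$ for $|\vt-\vt_0|<\pi$, and $k(\vt_0)=0$ because $f_R\to h$ uniformly. Again by convexity, the zeros of $k$ in this range form an interval. Its length is less than $\pi$ by the previous paragraph, so Lemma~\ref{lem local} applies to a slightly larger interval $I$. Thus near the given point, $M_f$ is the graph of the smooth function $\vt$ over a smooth SL. Exactness follows from Lemma~\ref{lem h}(iv), since the axis has codimension $8$ in $M_f$.
\end{proof}

\subsection{An Entire Solution}\label{sub exist}

\begin{proposition}[The Dirichlet Problem]\label{prop perron}
For all small $\tau>0$ there is a monotone solution $f_\tau$ on $\{R<1\}$, continuous up to $R=1$, such that
\[
f_\tau=f_0+\tau\cos\tfrac32\vt\ \text{ on }\{R=1\},\qquad|f_\tau-f_0|\le\tau,\qquad\Ar(h_{f_\tau})=0 .
\]
\end{proposition}

\begin{proof}
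Let $\mathcal S$ be the set of admissible functions $g$, continuous up to $R=1$, such that
\[
\det D^2g\ge\tfrac1{64}R^{-7/4}\ \text{ for }0<R<1,\qquad\Ar(h_g)\ge0,\qquad g\le f_0+\tau\cos\tfrac32\vt\ \text{ on }\{R=1\}.
\]
It contains $f_0-\tau$. For small $\tau$ it also contains $\underline f=2f_0-f_0(1)+\tau\chi(R)\cos\frac32\vt$, where the cutoff $\chi$ vanishes near $0$ and $\chi(1)=1$. By convexity, $\mathcal S$ is uniformly bounded above. It is closed under maxima: if $g_1(0)\ne g_2(0)$, the maximum agrees with one of the two functions near $R=0$, and otherwise Lemma~\ref{lem h}(ii) applies.

Let $f=\sup\mathcal S$ and $h=h_f$. Convexity along rays and $f\ge\underline f$ show that $f$ attains the boundary values continuously. By Lemma~\ref{lem h}(i), $f$ is a locally uniform limit of functions $g_j\in\mathcal S$. The $h_{g_j}$ are uniformly bounded and semiconvex, so they subconverge in $H^1$ to a support function $k$. Since $Rh_{g_j}\le g_j-g_j(0)$, we have $k\le h$. Hence $\Ar(h)\ge\Ar(k)\ge0$, and $f\in\mathcal S$.

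Replace $f$, on a small disc in $\{0<R<1\}$ and on its symmetric images, by the solution with the same boundary values. The result lies in $\mathcal S$ and is at least $f$. So $f$ is a solution.

\emph{Monotonicity.} For $0<\vt_0<\ell$, compare $f(R,\vt_0+t)$ with $f(R,\vt_0-t)$ on the convex sector $0\le t\le\ell$. They agree on the two sides, and the first is smaller on the arc. The comparison principle gives $f_\vt(R,\vt_0)\le0$.

\emph{The upper bound.} For $c>0$, the function $f-f_0+cR$ has no maximum in $\{0<R<1\}$. Indeed, at such a point $0\le D^2f\le D^2f_0-cD^2R$, which contradicts \eqref{eq MA}. If $f(0)>\tau$, the choice $c=f(0)-\tau$ therefore gives $f-f_0+cR\le f(0)$. Then $h\le-c$, contradicting Lemma~\ref{lem h}(i). So $f(0)\le\tau$, and letting $c\to0$ gives $f\le f_0+\tau$.

\emph{Exactness.} Suppose $\Ar(h)>0$. Then $h(\frac\pi2)>0$ by Lemma~\ref{lem h}(iii). A supporting linear function of $Rh$ along the ray $\vt=\frac\pi2$ gives
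\[
h\ge h(\tfrac\pi2)\sin\vt+c\cos\vt\qquad\text{on }[0,\ell],
\]
where $c\ge0$ by monotonicity. After decreasing $c$ slightly if $c>0$, we get $h>c\cos\vt$ on $[0,\ell]$. The periodic extension $k_0$ of $c\cos\vt$ from $[-\ell,\ell]$ is a support function. So for small $t>0$, $k=(1-t)h+tk_0$ is a support function with $k<h$ and $\Ar(k)>0$.

The function $\tilde f=f(0)+\epsilon+Rk+f_0$ is an admissible subsolution with $h_{\tilde f}=k$. Since $f\ge f(0)+Rh$ and $f_0=o(R)$, we can choose first $r$ and then $\epsilon>0$ so small that $\tilde f<f$ on $\{R=r\}$. Replacing $f$ by $\max\{f,\tilde f\}$ on $\{R\le r\}$ gives an element of $\mathcal S$ which exceeds $f$ at $R=0$. This is a contradiction.
\end{proof}

We now rescale these solutions. Let
\[
d_f(R)=\max_\vt\sum_{j=1}^4R^{j-9/8}|D^j(f-f_0)| .
\]
Fix $d_0>0$ so small that an exact $L_f$ is a graph with $|v|_3\le\delta_0$ over regions where $d_f\le d_0$. Proposition~\ref{prop smooth} gives $h_{f_\tau}(0)>0$, so $d_{f_\tau}(R)\to\infty$ as $R\to0$. On the other hand, $d_{f_\tau}\to0$ locally uniformly on $(0,1)$ as $\tau\to0$. Hence the largest $R_\tau<\frac12$ with $d_{f_\tau}(R_\tau)=d_0$ tends to $0$.

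The functions $R_\tau^{-9/8}\big(f_\tau(R_\tau R,\vt)-f_\tau(0)\big)$ have radial derivatives bounded above on bounded sets. By Lemma~\ref{lem h}(i) these derivatives are also bounded below. So a subsequence converges to a monotone solution $f$ on $\{R<\infty\}$ with
\[
d_f(1)=d_0,\qquad d_f\le d_0\ \text{ on }[1,\infty).
\]
Lemma~\ref{lem h}(iv), applied on the circle $R=1$, gives $\Ar(h_f)=0$. Thus Proposition~\ref{prop smooth} applies to $f$.

\begin{definition}\label{def Lbar}
Let $\iota:\Lb=M_f\to\C^9$ be the resulting SL immersion, dilated so that $h_f(0)=1$. The \emph{tip} of $\Lb$ is the point $q$ with $\iota(q)=(0,1)$ and $\vt(q)=0$.
\end{definition}

The tip is fixed by $SO(8)$ and by conjugation. The common fixed set of these maps in $\C^9$ is the line $\R\cdot(0,1)$, which is normal to $T_q\Lb=P_0$.

\subsection{Asymptotics and Rigidity}\label{sub asymp}
The end of $\Lb$ is a graph to which Corollary~\ref{cor amp}(ii) applies. In either alternative, elliptic estimates show that $v$ and all its derivatives tend to $0$. Let $w=(1+|\x|^2)^{1/2}$, and let $C^{k,1/2}_\alpha$ be the scale-invariant H\"older space of functions of growth $O(w^\alpha)$ on $\Lb$. Let $\beta$ be the odd primitive of $\lambda$ on $\Lb$. It is harmonic, $|\nabla\beta(q)|=\frac12$, and on the end $\beta=u-\frac12\rho u_\rho$ by \eqref{eq liouville}.

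\begin{lemma}\label{lem fred}
An odd harmonic function on $\Lb$ of growth $O(w^\gamma)$ vanishes. Every odd $\psi\in C^{2,1/2}_3$ satisfies
\[
\|\psi\|_{C^{2,1/2}_3}\le C\big(\|\Delta\psi\|_{C^{0,1/2}_1}+|\nabla\psi(q)|\big).
\]
\end{lemma}

\begin{proof}
The odd homogeneous harmonic functions on $\Cone$ are $\rho^\alpha\sin12js$ with $j\geq1$ and $\alpha(\alpha+7)=18j^2$. The only such degree in $[-1,3]$ is $\alpha=2$, and it is simple. By~\cite{LM,MP}, the operator $\Delta:C^{2,1/2}_\alpha\to C^{0,1/2}_{\alpha-2}$ on odd functions is Fredholm for $\alpha\in[-1,3]\setminus\{2\}$. Its index is locally constant and increases by $1$ at $\alpha=2$. No rate of convergence to $\Cone$ is needed, since $\Delta$ is a norm limit of operators that are exactly conical near infinity.

For $\alpha=-1$ the operator is an isomorphism by the maximum principle. It is then surjective for all the other weights too, because solving first on the end reduces the problem to compactly supported data. So the kernel is trivial for $\alpha=\gamma$ and is spanned by $\beta$ for $\alpha=3$. Since $\nabla\beta(q)\ne0$, the estimate follows.
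\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm SL}]
The first alternative in Corollary~\ref{cor amp}(ii) would give $\beta=O(w)$, contradicting Lemma~\ref{lem fred}. So $b^2\log\rho\to\frac{33}{35}$, and $|v-b\phi|_2=O(b^2)$ by \eqref{eq amp}. Since $u_\rho\ge0$ for $0\le s\le\frac\pi{12}$, we have $b>0$ for large $\rho$.
\end{proof}

\begin{lemma}[Rigidity]\label{lem rigid}
There is $\delta_1>0$ with the following property. Let $\nu$ be an equivariant normal field on $\Lb$ with $\nu(q)=0$ and $\sum_{j\le5}w^{j-1}|\nabla^j\nu|\le\delta_1$. If $\iota+\nu$ is an exact SL immersion, then $\nu=0$.
\end{lemma}

\begin{proof}
Let $m=\sup w^{-2}|\nu|<\infty$. Schauder estimates for the minimal surface system give $\|\nu\|_{C^{2,1/2}_2}\le Cm$. Since $\iota$ and $\iota+\nu$ are exact, we have
\[
\omega(\nu,d\iota)+\tfrac12\omega(\nu,d\nu)=-d\psi
\]
for an odd function $\psi\in C^{2,1/2}_2$. Thus $\nu-J\nabla\psi$ is bilinear in $\nu$ and $d\nu$, and $\nabla\psi(q)=0$. The angle of $\iota+\nu$ is $\operatorname{div}(-J\nu)+O(|d\nu|^2)$, and it vanishes. Therefore $\|\Delta\psi\|_{C^{0,1/2}_1}\le C\delta_1m$. Lemma~\ref{lem fred} now gives $m\le C\delta_1m$, so $m=0$ if $\delta_1$ is small.
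\end{proof}

\section{Lagrangian Mean Curvature Flow Solutions}\label{sec flow}

In this section we prove Theorem~\ref{thm main}. We consider sequences of initial data approaching $\Cone$, and show that all but finitely many of them develop the desired singularity.

\subsection{Initial Data}
\begin{definition}
A $G$-Lagrangian $F$ is \emph{$\delta$-close to $a\Lb$ to order $k$ in $B_r$} if $F^{-1}(B_r)$ is equivariantly identified with an open subset of $\Lb$ containing $q$ and $\{a|\iota|\le r/2\}$, on which $F=a\iota+\nu$ for a normal field $\nu$ with
\[
\nu(q)=0,\qquad\sum_{j\le k}w^{j-1}|\nabla^j\nu|\le\delta .
\]
Here, and from now on, $w=(a^2+|\x|^2)^{1/2}$. Derivatives of $\nu$ are taken on $a\Lb$.
\end{definition}

The scale $a$ is thus determined by $F(q)=(0,a)$. Along the flow, symmetry keeps $F_t(q)$ on the line $\R\cdot(0,1)$, and we define $a(t)$ by $F_t(q)=(0,a(t))$. In particular $|\partial_ta|=|\mathbf H(q)|$.

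We identify functions of $\rho$ with radial functions on $\R^{13}$, and write $\Box=\partial_t-\frac19\Delta_{\R^{13}}$. By Lemma~\ref{lem angle}, the linearization of LMCF at $\Cone$ is $\Box b=0$ on the mode $\phi$. Let $Y$ be the bounded solution of $\Box Y=0$ whose initial value $Y_0\ge0$ is a smooth radial bump supported in $3<\rho<4$. The kernel $t^{-13/2}e^{-9\rho^2/4t}$ increases in $t\in(0,3]$ when $\rho\ge3$. After normalizing $Y_0$, we thus have
\begin{equation}\label{eq Y}
\partial_tY(0,t)>0\ \text{ for }0<t\le3,\qquad Y(0,1)=1 .
\end{equation}

\begin{definition}\label{def seq}
A sequence of $G$-Lagrangians $F^j$, each with $\mathbf A$ and all its derivatives bounded, is \emph{prepared} if there are positive $a_j,\epsilon_j\to0$ and a constant $C$ such that, with $\Lambda_j=1/\epsilon_j$:
\begin{itemize}
\item[(a)] $F^j$ is $o(1)$-close to $a_j\Lb$ to order $10$ in $B_{4\Lambda_j}$, and $|\mathbf A|\le C/\Lambda_j$ outside $B_{\Lambda_j}$;
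\item[(b)] $w^k|\nabla^k\theta|\le C\epsilon_jw^\gamma$ in $B_{4\Lambda_j}$ for $k\le4$;
\item[(c)] $v/\epsilon_j\to(1-Y_0)\phi$ in $C^2_{loc}(\{0<\rho<\infty\})$.
\end{itemize}
\end{definition}

\begin{lemma}\label{lem data}
There is a prepared sequence of compactly supported Hamiltonian perturbations of dilates of $\Lb$ with $\sup|\theta|\to0$. There is also a prepared sequence of closed $G$-Lagrangians.
\end{lemma}

\begin{proof}
Let $a_j\to0$, and let $\epsilon_j>0$ be the amplitude of $a_j\Lb$ at $\rho=1$. By the proof of Theorem~\ref{thm SL}, $\epsilon_j\to0$ and $a_j\Lb$ satisfies $v/\epsilon_j\to\phi$ in $C^2_{loc}$. Subtract $\epsilon_j\rho^2Y_0\phi$ from the potential of $a_j\Lb$. The resulting angle is supported in $3\le\rho\le4$, and it is $O(\epsilon_j)$ together with its derivatives. This gives the first sequence.

For the second, cut the potential off to zero across $2\Lambda_j\le\rho\le3\Lambda_j$. Then attach the $\Lambda_j$-dilate of the fixed cap from Lemma~\ref{lem cap}.
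\end{proof}

Fix a prepared sequence. We drop the index $j$, let $F_t$, $t\in[0,T)$, be the maximal flows, and put $T'=\min\{T,2\}$. All statements below hold for large $j$. Constants are independent of $j$, and $o(1)$ refers to $j\to\infty$ unless stated otherwise.

\subsection{Trapping and Bounded Mean Curvature}
We decrease $\delta_1$ so that a normal field of size $\delta_1$ over $\Cone$, whose graph is an exact $G$-invariant Lagrangian, corresponds to a potential with $|v|_3\le\delta_0$, and vanishes if $v$ does.

\begin{lemma}[Trapping]\label{lem trap}
Uniformly for $t<T'$, the immersion $F_t$ is $o(1)$-close to $a(t)\Lb$ to order $5$ in $B_{2\Lambda}$, with $\theta=o(1)$ there and $0<a(t)=o(1)$. Outside $B_\Lambda$ we have $|\mathbf A|\le C/\Lambda$.
\end{lemma}

\begin{proof}
Since $T'/\Lambda^2\to0$, pseudolocality shows that $\Lambda^{-1}F_t\to\Cone$ in $C^5_{loc}(B_4\setminus\{0\})$, uniformly in $t<T'$. This controls $\theta$ on $\partial B_{3\Lambda}$ and $\mathbf A$ on $\partial B_\Lambda$. The maximum principle then gives $\theta=o(1)$ in $B_{3\Lambda}$. Applied to $\partial_t|\mathbf A|^2\le\Delta|\mathbf A|^2+C|\mathbf A|^4$, it gives the bound outside $B_\Lambda$.

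By continuity in $t$, it suffices to show that $\delta_1$-closeness on an interval $[0,t_j]$ implies $o(1)$-closeness there. On such an interval $|\mathbf A|\le C/w$, so $a^2$ and $w^2$ have bounded time derivatives. Interior estimates and (a) then give $|\nabla^k\mathbf A|\le Cw^{-1-k}$ for $k\le5$.

Suppose $\sum_{k\le5}w^{k-1}|\nabla^k\nu|$ is bounded below at a sequence of points, where the weight takes the values $w_j$. By the first paragraph, $w_j/\Lambda\to0$. After passing to a subsequence, there are two cases.

If $w_j/a$ is bounded, rescale the time slices by $a^{-1}$. The limit is an exact SL satisfying the hypotheses of Lemma~\ref{lem rigid}, so its normal field vanishes. If $w_j/a\to\infty$, rescale by $w_j^{-1}$. The limit is an exact SL graph over $0<\rho<\infty$ with $|v|_3\le\delta_0$, so $v=0$ by Corollary~\ref{cor amp}(i) with $\mu=0$. Both cases contradict the choice of points.

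Finally, $o(1)$-closeness gives $|\mathbf H|=o(1)/w$. Hence $\partial_t(a^2)=o(1)$ and $a(t)=o(1)$.
\end{proof}

The next proof combines a blow-up argument with a Liouville theorem, as in~\cite{BK,STW,SS2,SS3}. Because $\theta$ is odd, we can use a weight exponent close to $2$.

\begin{lemma}[Decay of the Angle]\label{lem theta}
For $t<T'$ and $k\le2$, we have $w^k|\nabla^k\theta|\le C\epsilon w^\gamma$ in $B_\Lambda$.
\end{lemma}

\begin{proof}
By parabolic estimates and (b), it suffices to prove the case $k=0$ in $B_{2\Lambda}$. Suppose this fails. Then along a subsequence there are times $t_j$ such that the maximum $M_j$ of $|\theta|/(\epsilon w^\gamma)$ over $\overline B_{2\Lambda}\times[0,t_j]$ is attained at time $t_j$, and $M_j\to\infty$. Let $w_j$ be the weight at a maximum point. Since $|\theta|\le1$, we have $w_j\le\epsilon^{-1/\gamma}=o(\Lambda)$.

Rescale parabolically by $w_j^{-1}$ about $(0,t_j)$, and let $\psi_j=\theta/(M_j\epsilon w_j^\gamma)$. By Lemma~\ref{lem trap}, the flows subconverge to a static dilate of $\Lb$, or to the static cone $\Cone\setminus\{0\}$ with $w=|\x|$. The initial values of $\psi_j$ tend to zero. The caloric barriers $|\x-\x_0|^2+18t$ therefore show that, locally, $|\psi_j|\le o(1)+C\tau$ at rescaled time $\tau$ after the initial time. Extending by zero to earlier times if necessary, we obtain in the limit a nonzero, odd, ancient solution $\psi$ of the heat equation with $|\psi|\le w^\gamma$.

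Interior estimates give $|\partial_t\psi|\le Cw^{-1/10}$. Since $\Delta w^2=18$ and $|\nabla w^2|\le2w$, the function $(w^2+t-t_0)^{-1/20}$ is a supersolution for $t\geq t_0$. The maximum principle gives
\[
|\partial_t\psi|\le C(w^2+t-t_0)^{-1/20};
\]
on the cone, one first adds a small multiple of the superharmonic function $|\x|^{-1}$. Letting $t_0\to-\infty$ shows that $\psi$ is harmonic. On $\Lb$ it vanishes by Lemma~\ref{lem fred}. On $\Cone$ it vanishes by separation of variables, since $\gamma$ is not the degree of an odd homogeneous harmonic function. This is a contradiction.
\end{proof}

\subsection{Formation of the Singularity}
Fix $r_0$ such that $\Lb$ is a graph with $|v|_3\le\delta_0/2$ for $\rho\ge r_0/2$. By Lemmas~\ref{lem trap} and~\ref{lem theta}, Proposition~\ref{prop amp} applies to each $F_t$, $t<T'$, with
\[
\rho_0=r_0a(t),\qquad\rho_1=\Lambda/4,\qquad\mu=C\epsilon .
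\]
In this region we also have
\begin{equation}\label{eq vt}
|v_t|_2=|\rho^{-2}\theta|_2\le C\epsilon\rho^{-1/10}.
\end{equation}
The amplitude of $\Lb$ is positive and decays only logarithmically. By Lemma~\ref{lem trap}, we can therefore fix $r_1>10r_0$ and $b_1>0$ such that for all $t<T'$,
\begin{equation}\label{eq start}
b\ge b_1\quad\text{and}\quad E_-<b^4\qquad\text{at }\rho=r_1a(t).
\end{equation}

\begin{proposition}\label{prop sing}
We have $T\to1$ as $j\to\infty$. For $t<T$,
\begin{gather}
a(t)\le C\big(\epsilon(T-t)\big)^{10},\label{eq a}\\
|v|_2\le C\epsilon\big(\rho^{\gamma}+(T-t)\rho^{-1/10}\big)\qquad\text{for }\ \rho_c(t):=\big(\epsilon(T-t)\big)^9\le\rho\le1 .\label{eq v}
\end{gather}
\end{proposition}

\begin{proof}
By (c) and \eqref{eq vt}, $|v|_2=O(\epsilon)$ on compact subsets of $\{\rho>0\}$. There $b/\epsilon$ is uniformly Lipschitz, and $\Box b=O(\epsilon^2)$ by Lemma~\ref{lem angle}. Any limit $B$ of $b/\epsilon$ thus solves $\Box B=0$ on $\R^{13}\setminus\{0\}$, with $|B-(1-Y_0)|\le Ct\rho^{-1/10}$. The singularity at $0$ is removable, so $B=1-Y$. That is,
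\begin{equation}\label{eq limit}
b/\epsilon-(1-Y)\to0\qquad\text{locally uniformly in }\rho>0,\text{ uniformly in }t<T'.
\end{equation}

We next show that the amplitude cannot become very negative while the flow is smooth. Let $y=b+C_0(E_+-E_-)$. By \eqref{eq amp} we have $b'\ge-\frac12|b|-C_0E$, and so
\[
y'\ge-\tfrac12|y|+(\gamma-\tfrac32)C_0E\ge-\tfrac12|y| .
\]
By \eqref{eq start}, $y>0$ at $\rho=r_1a(t)$. Hence $y>0$, and $b\ge-C\epsilon\rho^\gamma$, for $r_1a(t)\le\rho\le1$.

Let $T_\infty$ be a subsequential limit of $T'$. Then \eqref{eq limit} gives $1-Y(\rho,T_\infty)\ge-C\rho^\gamma$. Letting $\rho\to0$ and using \eqref{eq Y}, we get $T_\infty\le1$. So $T=T'<2$ for large $j$.

The function $a^2$ is Lipschitz and the curvature must blow up at time $T$, so Lemma~\ref{lem trap} forces $a(t)\to0$. Lemma~\ref{lem theta} gives $|\partial_ta|\le C\epsilon a^{9/10}$, and integration yields \eqref{eq a}.

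As $t\nearrow T$, the potentials converge to a potential on $0<\rho<\Lambda/4$ which satisfies the hypotheses of Corollary~\ref{cor amp}(i). Hence
\begin{equation}\label{eq vT}
|v(\cdot,T)|_2\le C\epsilon\rho^\gamma\qquad\text{for }0<\rho\le1.
\end{equation}
Together with \eqref{eq limit}, this gives $Y(0,T_\infty)=1$, so $T_\infty=1$. Finally, \eqref{eq a} shows that $\rho_c(t)>r_1a(\tilde t)$ for all $\tilde t\ge t$. So \eqref{eq v} follows from \eqref{eq vT} by integrating \eqref{eq vt}.
\end{proof}

\subsection{The Blow-Up Rate}

\begin{lemma}[Linear Vanishing of the Amplitude]\label{lem linear}
For each large $j$ there is $m>0$ such that
\[
b\big((T-t)^3,t\big)=(m+o(1))(T-t)\qquad\text{as }t\nearrow T .
\]
\end{lemma}

\begin{proof}
Differentiating $v_t=\rho^{-2}\theta$ in time and using Lemma~\ref{lem angle}, we find $|\Box b_t|\le C\rho^{-2}|v|_2|v_t|_2$. Let $\chi$ be a cutoff with $\chi=0$ on $[0,1]$ and $\chi=1$ on $[2,\infty)$. On the unit ball of $\R^{13}$, define
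\[
\Theta=\epsilon^{-1}\chi(\rho/\rho_c)\,b_t .
\]
Derivatives of the cutoff contribute $O(\rho^{-21/10})$ to $\Box\Theta$. They are supported where $\rho\sim\rho_c$, and there $1\le C\epsilon(T-t)\rho^{-1/9}$. Together with \eqref{eq vt} and \eqref{eq v}, this gives
\[
|\Box\Theta|\le C\epsilon\big(\rho^{-1/4}+(T-t)\rho^{-9/4}\big).
\]
Extend $\Box\Theta$ by zero outside the unit ball, and set
\[
P(\cdot,t)=\int_0^te^{\tau\Delta/9}\,\Box\Theta(\cdot,t-\tau)\,d\tau .
\]
For $0<\alpha<13$ we have $e^{\tau\Delta/9}\rho^{-\alpha}\le C(\rho^2+\tau)^{-\alpha/2}$. So the integrand is bounded by
\[
C\epsilon\big(\tau^{-1/8}+(T-t)(\rho^2+\tau)^{-9/8}\big),
\]
and the range $\tau\le\tau_0$ contributes at most $C\epsilon\big(\tau_0^{7/8}+(T-t)\rho^{-1/4}\big)$. The contribution of $\tau\ge\tau_0$ is continuous up to $(\rho,t)=(0,T)$. It follows that $|P|\le C\epsilon\rho^{-1/4}$ for $\rho\le1$, and that $P$ has a limit of size $O(\epsilon)$ as
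\begin{equation}\label{eq approach}
(\rho,t)\to(0,T)\qquad\text{with}\qquad(T-t)\rho^{-1/4}\to0 .
\end{equation}

The difference $\Theta-P$ solves $\Box(\Theta-P)=0$ on the unit ball and is bounded by $C\rho^{-1/4}$. Its derivatives on $\{\rho\le\frac12\}\times[\frac12,T)$ are therefore bounded uniformly in $j$. By \eqref{eq limit}, it converges to $-\partial_tY$ as $j\to\infty$. Hence for each large $j$, the function $b_t$ has a limit $-m$ along \eqref{eq approach}, and $m/\epsilon\to\partial_tY(0,1)>0$ as $j\to\infty$. Now integrate $b_t$ from $t$ to $T$ at the fixed radius $(T-t)^3$, and use \eqref{eq vT}.
\end{proof}

\begin{proposition}\label{prop rate}
For each large $j$, we have $(T-t)^2\log\dfrac1{a(t)}\to\dfrac{33}{35\,m^2}$ as $t\nearrow T$.
\end{proposition}

\begin{proof}
Fix $j$; in this proof $o(1)$ refers to $t\nearrow T$. Put $\rho_*=(T-t)^3$ and $b_*=b(\rho_*,t)$. For $t$ near $T$ we have $r_1a<\rho_*$ and $0<b_*<b_1$. Since $3\gamma>4$, we also have $E_+\le b_*^4$ for $\rho\le\rho_*$.

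Follow $b$ outward from $\rho=r_1a$, where \eqref{eq start} holds. As long as $b\ge b_*$ and $E_-\le b^4$, equation \eqref{eq amp} gives
\begin{equation}\label{eq final}
|(b^{-2})'-2\kappa|\le4C_0b .
\end{equation}
Then $b$ and $E_-/b^4$ are both decreasing. So \eqref{eq final} persists up to the first radius at which $b=b_*$. From that radius up to $\rho_*$ we have $E\le2b_*^4$, so $b'<0$ whenever $b=b_*$. Thus $b$ cannot return to the value $b_*$, and that first radius is $\rho_*$ itself.

Hence \eqref{eq final} holds on $[r_1a,\rho_*]$. It gives first $b\le C(1+\log(\rho/r_1a))^{-1/2}$, and then
\[
b_*^{-2}=(2\kappa+o(1))\log(\rho_*/a).
\]
Lemma~\ref{lem linear} completes the proof, since $\log\rho_*=o\big((T-t)^{-2}\big)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm main}]
Take any prepared sequence and any large $j$. By Lemma~\ref{lem trap}, the curvature stays bounded away from the origin, and $\sup|\mathbf A|\sim1/a(t)$. So (1) follows from Proposition~\ref{prop rate}, for some $c>0$. Lemmas~\ref{lem trap} and~\ref{lem theta} give (2), since $|\mathbf H|=|\nabla\theta|$.

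By \eqref{eq v}, the parabolic rescalings about $(0,T)$ converge to $\Cone$ with multiplicity one away from the origin. Lemma~\ref{lem trap} bounds the volume in $B_r$ by $Cr^9$ for $r\le1$, so (3) follows. By Lemmas~\ref{lem trap} and~\ref{lem theta} and interior estimates, $a(t)^{-1}F_t$ subconverges smoothly as $t\nearrow T$, and every limit is an exact SL satisfying the hypotheses of Lemma~\ref{lem rigid}. This proves (4).

Now apply these conclusions to the two sequences of Lemma~\ref{lem data}. For the non-compact sequence, the maximum principle keeps $\sup|\theta|$ small. Suppose (5) failed for infinitely many members of the closed sequence. Choosing the offending perturbations sufficiently small, we would obtain a prepared sequence with no member satisfying (1)--(4), which is impossible. Finally, parabolic dilation by a factor $r$ multiplies $c$ by $r^4$, so every $c>0$ occurs.
\end{proof}

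\appendix
\section{Assorted Computations}\label{app}

\subsection{The Angle of a Graph}\label{app angle}
\begin{proof}[Proof of Lemma~\ref{lem angle}]
Up to orientation, $\Omega$ restricts to the product of $iz^7dz\wedge d\zeta$ and the volume form of $\mathbb S^7$. With $\xi=\rho+iu_\rho$,
\[
iz^7dz\wedge d\zeta=iZ^3\big(\tfrac12dZ+iZ\,ds\big)\wedge(d\xi-8i\xi\,ds)=Z^3(D+iN)\,d\rho\wedge ds,
\]
where $D$ is as stated and $N=Zu_{\rho\rho}+4Z_\rho u_\rho-\frac12Z_s$. Substituting \eqref{eq graph} gives \eqref{eq N}. The formulas for $\mathcal L$ and $Q$ follow from $u_\rho=\rho v_1$ and $u_{\rho\rho}=v_2$.

Since $\omega=d\rho\wedge d\eta+ds\wedge dp$, the velocity of a family of graphs contracts with $\omega$ to $-du_t$, while $\mathbf H$ contracts to $-d\theta$. So LMCF says that $u_t-\theta$ is constant in space. The constant is zero because both terms are odd.
\end{proof}

\subsection{The Approximate Solution}\label{app approx}
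For $v$ independent of $\sigma$,
\[
\mathcal Lv+Q(v)=v_{ss}+144v-68vv_s+576v^3 .
\]
Substituting $v=b\sin12s+c_2b^2\sin24s+c_3b^3\sin36s$ gives
\[
-(432c_2+408)\,b^2\sin24s+(408c_2+432)\,b^3\sin12s-(1152c_3+1224c_2+144)\,b^3\sin36s+O(b^4).
\]
With $c_2=-\frac{17}{18}$ and $c_3=\frac{253}{288}$, this equals $\frac{140}3b^3\phi+O(b^4)$. The last term of \eqref{eq V} changes $\mathcal LV+Q(V)$ by
\[
-88\kappa b_*^3\phi+O\big(b_*^4(1+|\sigma-\sigma_*|)\big),
\]
and the same bound holds for derivatives of the error. Since $88\kappa=\frac{140}3$, we obtain $\|\mathcal LV+Q(V)\|_0\le Cb_*^4$.

\subsection{Closing the End}
\begin{lemma}\label{lem cap}
The truncated cone $\Cone\cap\{1\le\rho\le7\}$ extends, by a piece lying in $\{|\x|\ge7\}$, to a compact, connected, immersed, exact, $G$-equivariant Lagrangian with real-valued odd angle, whose only boundary is $\Cone\cap\{\rho=1\}$.
\end{lemma}

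\begin{proof}
Let $0\le\chi(\rho)\le1$ be supported in $[7,13]$, with $\chi=1$ on $[9,11]$ and $|\chi'|\le1$. For $k=1200$ and $1\le c\le\frac32$, put
\[
u=c\,\chi(\rho)\big((\rho-10)\sin ks-\tfrac14\sin2ks\big),
\]
and define $Z$ by \eqref{eq graph}. On the closed curve $\rho=10+\cos ks$ we have $u_s=ck/2$ and $|u_\rho|\le c$, so $Z<0$ there. Everywhere $|u_\rho|<\rho$, and hence $c\,\partial_cZ=8(u_\rho^2-\rho^2)\ne0$ on $\{Z=0\}$. By Sard's theorem we can choose $c$ so that $0$ is a regular value of $Z$.

Consider the manifold
\[
\big\{(\mathbf y,\rho,s)\in\R^8\times[1,\infty)\times\R:\ |\mathbf y|^2=Z(\rho,s)\big\}\Big/\,(\mathbf y,s)\sim(-\mathbf y,s+\pi).
\]
Its component containing $\{\rho=1\}$ is compact. Map this component to $\C^9$ by
\[
\big(e^{is}\mathbf y,\ e^{-8is}(\rho+iu_\rho)\big).
\]
Where $Z>0$ this is the graph of $u$. By \eqref{eq liouville} and continuity, $\lambda$ pulls back to $d(u-\frac12\rho u_\rho)$.

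To see that the map is an immersion at $\mathbf y=0$, we must show that $d\zeta$ is injective on $\ker dZ$ in the $(\rho,s)$-plane. Suppose a vector is annihilated by both $dZ$ and $d\zeta$. Contracting it with the Lagrangian identity $dZ\wedge ds+i\,d\zeta\wedge d\bar\zeta=0$ shows that it is annihilated by $ds$. It is then annihilated by $d\rho$, so it vanishes.

Finally, where $Z>0$ the tangent plane of the surface $(z,\zeta)$ is transverse to the span of $\partial_p$ and $\partial_\eta$. In the unitary coframe $(e^{-is}dz,e^{8is}d\zeta)$ this span is $\R\times i\R$. The tangent plane is therefore the graph of a symmetric $2\times2$ matrix $S$ over $i\R\times\R$, and $\theta=\operatorname{tr}\arctan S$ is real-valued and odd. It extends across $\{\mathbf y=0\}$, which has codimension $8$.
\end{proof}

\end{document}
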